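# The Lee–Yang circle is a natural boundary for the planar Ising model at every low temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p(z)$ be the pressure of the square lattice Ising ferromagnet as a function of the fugacity. We prove that at every sufficiently low temperature, $p$ has no analytic continuation through any point of the unit circle. In fact, its $k$-th derivative reaches the size $(k!)^2\beta^{-2k}$ on every arc, up to factors $C^{\pm k}$. Consequently, the limiting density of Lee–Yang zeros is nowhere real analytic, and the pressure cannot be continued around Isakov's singularity at zero field. This disproves the "standard analyticity assumption" for the lattice model.

## 1. Introduction.

Consider the nearest-neighbor Ising ferromagnet on $\mathbb Z^2$ at inverse temperature $\beta$ and in a dimensionless field $\mathsf h$. Let $t=e^{-2\beta}$ and $z=e^{-2\mathsf h}$. Up to an elementary factor, the partition function of a box $\Lambda$ with plus boundary conditions is
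$$Z_\Lambda(z)=\sum_{A\subset\Lambda}t^{|\partial A|}z^{|A|},$$
where $|\partial A|$ counts the bonds leaving $A$. By the Lee–Yang Theorem [LY], the pressure $p(z)=\lim|\Lambda|^{-1}\log Z_\Lambda(z)$ extends holomorphically from $0<z<1$ to the unit disc. Our main result says that it extends no further.

**Theorem A.** *There is a $\beta_0$ such that, for every $\beta\ge\beta_0$, the unit circle is a natural boundary for $p$.*

This follows from a two-sided estimate that holds on every arc.

**Theorem A′.** *There are absolute constants $\beta_0$ and $C$ with the following property. For every $\beta\geq\beta_0$, the function $p$ is $C^\infty$ on the closed disc. If $k\ge k_0(\beta)$ and $I\subset\mathbb R$ is a closed interval of length at least $C\beta^2/k$, then*
$$\Big(\frac1{C\beta^{2}}\Big)^k(k!)^2\ \le\ \max_{\theta\in I}\Big|\frac{d^k}{d\theta^k}p(e^{i\theta})\Big|\ \le\ \Big(\frac C{\beta^{2}}\Big)^k(k!)^2 .$$

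Droplet theory [Fi, La] predicts a singularity at $z=1$. Isakov [I] proved this at low temperature on $\mathbb Z^d$, $d\geq 2$, by showing that the derivatives at that point grow like $(k!)^{d/(d-1)}$. Friedli and Pfister extended his theorem to general two-phase models [FP1], and they posed the problem of whether the pressure can be continued *around* the singularity [FP2].

In the physics literature it is usually assumed that it can, and that $z=1$ is the only singular point of the circle. This is known as the standard analyticity assumption; see [FZ], and see [AJJMM, §3.1] for its formulation on the square lattice. Theorem A disproves it and answers the question of [FP2] negatively for this model.

Kaschner and Roeder [KR] studied the Diamond Hierarchical Lattice, building on work of Bleher, Lyubich, and Roeder [BLR]. At each point of the circle, they obtained non-analyticity of the density of zeros for a dense set of temperatures. Their model for this result is the statement of Theorem A on $\mathbb Z^d$, which [KR, §5] attributes to Isakov. Isakov's theorem, however, concerns the single point $z=1$; compare its statements in [BLR] and [FP2].

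Two other lines of work are related. Rutkevich [Ru] found, by a perturbative calculation, lattice corrections to the droplet formula that oscillate in $1/\mathsf h$. Luo and Tian [LT1, LT2] proved that the pressure is differentially transcendental in the temperature at fixed nonzero field. They use the dominance of nearly square droplets in the formal low-temperature series for $|z|>1$, established for polygons in [PO].

Isakov's argument relies on large droplets contributing with a common sign at $z=1$. At any other point of the circle their weights oscillate, and we must exclude cancellation at each individual temperature. We do so in three steps.

First, we pass to a coordinate $q$ in which a large droplet has volume weight exactly $q^{\rm area}$. This coordinate plays the role of the co-dimension 1 Böttcher function of [KR]. Second, we replace the sum over droplets by a sum over closed walks, which is the trace of the logarithm of a perturbed Harper operator. Third, we show that a continuation of this trace would produce a holomorphic approximate zero of a large determinant. This is ruled out by subharmonicity and the Desnanot–Jacobi identity. The only lower bound needed is for the determinant of a diagonally dominant matrix.

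Section 2 sets up the estimates used to discard terms. The first two steps occupy §3, and the third is Theorem B in §4. Theorem A′ is deduced in §5, and its physical consequences are described in §6.

## 2. Paths, areas, and Fourier tails.

Let $b=2\beta$, so that $t=e^{-b}$. We work at a large integer scale $L$ and put
$$\kappa=\tfrac1{2000},\qquad \delta=10^{-5},\qquad \ell=\lfloor\delta L\rfloor,\qquad \eta_0=16b/L .$$
We always assume that $b$ exceeds a large absolute constant, and then that $L\ge L_0(b)$. The constants $c,C>0$, and those implicit in $O(\cdot)$, depend on neither $b$ nor $L$. Thus $e^{O(b)}$ and powers of $L$ are $e^{O(L)}$, while $e^{O(L)}\le t^{-cL}$ for any prescribed absolute constant $c$.

A *coefficient* is a function of $q$ that is continuous on the annulus $|\log|q||\le\eta_0$ and holomorphic inside it. Its supremum norm is denoted by $\|\cdot\|$.

### 2.1. Paths.

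A word $w$ in the horizontal steps $U^{\pm1}$ and the vertical steps $V^{\pm1}$ describes a lattice path from the origin. Let $|w|$ be its length and $(x(w),y(w))$ its endpoint. Put $d(w)=|x(w)|+|y(w)|$ and $a(w)=\int_w y\,dx$. Then
$$a(ww')=a(w)+a(w')+y(w)x(w'),\qquad |a(w)|\le|w|^2/4. \tag{2.1}$$
Suppose $w$ is closed, with length $m$, vertical extent $h$, and $m_1$ horizontal steps. Measuring $y$ from the middle of its range gives
$$|a(w)|\le hm_1/2\le h(m/2-h)\le m^2/16. \tag{2.2}$$

We call a word *slack* if $d(w)\le|w|/2$. A closed word of length $m$ and area $a$ is *fat* if
$$L<m<9L\quad\text{and}\quad 16a>(m-\ell/16)^2. \tag{2.3}$$
Closed words are read cyclically.

**Lemma 2.1.** *Let $w$ be fat.*

*(i) Two vertices separated by at least $\ell/2$ steps in both directions along $w$ are at lattice distance greater than $\ell/20$.*

*(ii) Any disjoint slack subwords of $w$, each of length at most $\ell$, have total length less than $\ell/4$.*

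*Proof.* If (i) fails, join the two vertices by a shortest path. This splits $w$ into closed paths of lengths at most $m'+\ell/20$ and $m''+\ell/20$, where $m'+m''=m$ and $m'm''\ge\ell m/4$. By (2.2), $16a\le m^2-\ell m/4$, contrary to (2.3).

In (ii), suppose the total length is $n\ge\ell/4$, and replace each subword by a shortest path. Apply (2.2) to the shortened path and to each of the loops cut off. This gives
$$16a\le(m-n/2)^2+\tfrac94\ell n\le m^2-mn/2\le m^2-m\ell/8,$$
again contrary to (2.3). ∎

### 2.2. Fourier tails.

For an absolutely convergent Fourier series $f=\sum\hat f(n)q^n$, let
$$S_Nf=\sum_{n\le N^2}\hat f(n)q^n,\qquad [f]=\sup_{L/2\le N\le2L}\ t^{-4N}\sum_{n\ge N^2}|\hat f(n)|.$$
Here $N$ is real, and $S_Nf$ is holomorphic for $|q|>1$. We call $f$ *negligible* if $[f]\le t^{cL}$, and write $f\sim g$ if $f-g$ is negligible.

An *area series of size $\varepsilon$* is a sum $\sum_Pc_P(q)q^{a_P}$ with coefficients $c_P$ and integers $a_P$, whose terms carry integer lengths $m_P\geq0$ satisfying
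$$a_P\le m_P^2/16,\qquad \sum_{m_P=m}\|c_P\|\le\varepsilon(Ct)^m .$$
A term is fat if $(m_P,a_P)$ satisfies (2.3).

**Lemma 2.2.** *An area series $f$ of size $\varepsilon$ satisfies $\sum|\hat f(n)|\le2\varepsilon L$ and $[f]\le\varepsilon e^{O(L)}$. If it has size $1$ and no fat terms, then it is negligible.*

*Proof.* Cauchy's estimate gives $|\hat c_P(n)|\le\|c_P\|e^{-\eta_0|n|}$, which implies the first bound. Next, note that
$$\eta_0(N^2-\mu^2/16)\ge2b(4N-\mu)\qquad\text{for } N\ge L/2,\quad 0\le\mu\le4N. \tag{2.4}$$
Taking $\mu=4\sqrt{\max(a_P,0)}\le m_P$, we obtain $[c_Pq^{a_P}]\le L\|c_P\|\,t^{\chi-m_P}$, where
$$\chi=m_P-\mu+\operatorname{dist}(\mu,[2L,8L])\ \ge\ \max\{m_P-\mu,\ \operatorname{dist}(m_P,[2L,8L])\}.$$
Thus $[f]\le\varepsilon L\sum_mC^mt^{(m-8L)_+}\le\varepsilon e^{O(L)}$. A term that is not fat has $\chi\ge\ell/16$, and hence $\chi\ge\ell/32+(m_P-8L)_+/2$. This gives the last assertion. ∎

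## 3. Reduction to a sum over closed walks.

Let $\operatorname{tr}w=q^{a(w)}$ if $w$ is closed, and $\operatorname{tr}w=0$ otherwise. By (2.1), this defines a trace on the group algebra of the free group on $U,V$. For a small element $K$ of this algebra and $|q|=1$, put
$$G_K(q)=-\operatorname{tr}\log(1-K)=\sum_{r\ge1}\frac1r\operatorname{tr}K^r .$$
For $K_0=t(U+U^{-1}+V+V^{-1})$, this is the familiar relation between areas of closed walks and the Harper operator; see [OWW].

**Definition.** A finite sum $K=\sum k_{x,y}(q)U^xV^y$ with coefficients $k_{x,y}$ is *admissible* if only exponents $x\ge-1$ occur, and the coefficients $k'_{x,y}$ of $K-K_0$ satisfy
$$\sum_{x,y}\|k'_{x,y}\|\,t^{-(1+\kappa/2)(|x|+|y|)}\le2t^\kappa. \tag{3.1}$$

In this case $G_K=\sum_Pc_Pq^{a_P}$. Here $P$ runs over the sequences $(x_i,y_i)_{i\le r}$ for which the path $U^{x_1}V^{y_1}\cdots U^{x_r}V^{y_r}$ is closed, and $c_P=r^{-1}\prod k_{x_i,y_i}$. We write $m_P$, $a_P$, and $h_P$ for the length, area, and vertical extent of this path. By (3.1), we have $\sum\|k_{x,y}\|(100t)^{-|x|-|y|}\le1/20$, so
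$$\sum_P\|c_P\|(100t)^{-m_P}\le\tfrac1{10}. \tag{3.2}$$
In particular, $G_K$ is an area series of size $1$.

The purpose of this section is to prove the following.

**Proposition 3.1.** *There are a holomorphic function $\xi(\zeta)$ on $|\operatorname{Re}\zeta|\le\eta_0$, an area series $f$ of size $1$, and an admissible $K$ such that*

*(i) $|\xi'|\le2$, and $\xi$ maps the imaginary axis onto itself;*

*(ii) $|f(e^\zeta)-p(e^{\xi(\zeta)})|\le t^{L^2/5}$ for imaginary $\zeta$; and*

*(iii) $f\sim G_K$.*

### 3.1. Contours.

Place the spins on the unit squares, or *cells*, of $\mathbb Z^2$. Split each vertex into two, one keeping the north and east edges and the other the south and west edges. Join the two by an edge of length zero. The result is a honeycomb graph whose faces are the cells.

A *contour* $\gamma$ is a cycle in this graph. Its length is $|\gamma|$, and it encloses $v(\gamma)$ cells. Finite sets of cells correspond bijectively to finite families $\Gamma$ of disjoint contours: the set $A(\Gamma)$ consists of the cells enclosed an odd number of times.

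Let $Z_\gamma(z)$ be the sum of $t^{|\Gamma|}z^{|A(\Gamma)|}$ over the families lying inside $\gamma$ and disjoint from it, where $|\Gamma|$ denotes total length. Put
$$W_\gamma(z)=t^{|\gamma|}z^{v(\gamma)}\frac{Z_\gamma(1/z)}{Z_\gamma(z)},\qquad \Xi(\mathcal S)=\sum_{\Gamma\subset\mathcal S\text{ disjoint}}\ \prod_{\gamma\in\Gamma}W_\gamma .$$
Summing over outermost contours and iterating shows that $Z_\Lambda$ and $Z_\gamma$ equal $\Xi(\mathcal S)$, where $\mathcal S$ is the corresponding set of allowed contours.

We use the theorem of Kotecký and Preiss [KP] in the following form, in the plane or on a torus.

**Cluster Expansion.** *Suppose $|W_\gamma|\le\varepsilon^{|\gamma|}$ for all $\gamma$ in a finite set $\mathcal S$, where $\varepsilon$ is below an absolute constant. Then $\Xi(\mathcal S)=\exp\sum_{\mathcal C}\phi(\mathcal C)$, summed over the clusters, that is, the subsets $\mathcal C\subset\mathcal S$ with connected union. The term $\phi(\mathcal C)$ is a holomorphic function of the weights in $\mathcal C$ alone. The clusters through any one vertex satisfy*
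$$\sum|\phi(\mathcal C)|\,(C\varepsilon)^{-|\mathcal C|}\le1,$$
*where $|\mathcal C|$ is the total length.*

We claim that $W_\gamma$ is holomorphic and $|W_\gamma|\le t^{|\gamma|}$ on the closed unit disc. If this holds for the contours inside $\gamma$, then $Z_\gamma$ has no zeros there. Since $z^{v(\gamma)}Z_\gamma(1/z)$ is a polynomial and $|W_\gamma|=t^{|\gamma|}$ on the circle, the claim follows from the maximum principle and induction.

Therefore $p$ is the uniformly convergent sum of $\phi(\mathcal C)$ over clusters modulo translation. It is continuous on the closed disc, and $|p|\le1$.

Let $Z^{\mathbb T}=\sum t^{|\Gamma|}z^{|A(\Gamma)|}$ on the torus of side $L^2$, allowing only the projections of planar contours of diameter at most $L^2/4$. Diameters are taken in the maximum norm. This sum is also of the form $\Xi(\mathcal S)$. Clusters of length less than $L^2/4$ are the same as in the plane, so
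$$|L^{-4}\log Z^{\mathbb T}(z)-p(z)|\le t^{L^2/5}\qquad(|z|\le1). \tag{3.3}$$

### 3.2. The coordinate $q$.

Call a contour *small* if its diameter is at most $\ell$, and *large* otherwise. Let $p_{\rm sm}=L^{-4}\log\Xi(\mathcal S_{\rm sm})$, where $\mathcal S_{\rm sm}$ is the set of small contours on the torus. Truncations of this kind are standard; see [I, FP1].

**Lemma 3.2.** *For $z=e^\xi$ with $|\operatorname{Re}\xi|\le2\eta_0$, the weight of each small contour is holomorphic and satisfies $|W_\gamma|\le t^{|\gamma|/2}$. Moreover, $|p_{\rm sm}|\le1$ and $|\partial_\xi p_{\rm sm}|\le1/10$.*

*Proof.* We prove the bound together with $|\partial_\xi\log W_\gamma|\le2v(\gamma)$, by induction on $v(\gamma)$. Suppose both hold on a set $\mathcal S$ of contours whose interiors lie in a set of $v$ cells. By the cluster expansion, removing all contours that meet $\gamma'$ changes $\log\Xi(\mathcal S)$ by at most $2|\gamma'|$. Hence
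$$|\partial_\xi\log\Xi(\mathcal S)|\le\sum_{\gamma'\in\mathcal S}2v(\gamma')\,t^{|\gamma'|/2}e^{2|\gamma'|}\le v/10 .$$
Applied to $Z_\gamma(z^{\pm1})$, this gives the bound on $\partial_\xi\log W_\gamma$. We have $v(\gamma)\le\ell|\gamma|/2$ by (2.2), so integration from the imaginary axis gives $|W_\gamma|\le t^{(1-32\delta)|\gamma|}$. This completes the induction. The assertions about $p_{\rm sm}$ follow on taking $\mathcal S=\mathcal S_{\rm sm}$. ∎

Define $q=e^\zeta$ by
$$\zeta=\xi+p_{\rm sm}(e^{-\xi})-p_{\rm sm}(e^{\xi}).$$
This map preserves the imaginary axis, commutes with translation by $2\pi i$, and satisfies $|d\zeta/d\xi-1|\le1/5$. By the contraction principle, it has an inverse $\xi(\zeta)$ on $|\operatorname{Re}\zeta|\le\eta_0$, with values in the strip of Lemma 3.2. Holomorphic functions of $z$ on that strip thereby become coefficients.

We put $f(q)=L^{-4}\log Z^{\mathbb T}(z)$ for $|q|=1$. Parts (i) and (ii) of Proposition 3.1 then hold, the latter by (3.3).

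### 3.3. A single large contour.

For a cluster $\mathcal C$ of small contours, the cells touching its honeycomb vertices form an edge-connected set $X$ with $|X|\le4|\mathcal C|$. Let $\phi_X(z)$ be the sum of $\phi(\mathcal C)$ over the clusters giving $X$. There are at most $C^n$ connected sets of $n$ cells containing a given cell $o$. Therefore
$$p_{\rm sm}=\sum_{X\ni o}\frac{\phi_X}{|X|},\qquad \sum_{X\ni o}t^{-|X|/10}\sup_{|\operatorname{Re}\xi|\le2\eta_0}|\phi_X|\le1. \tag{3.4}$$

Fix a family $\Gamma$ of disjoint large contours, and let $A=A(\Gamma)$. A cluster avoids $\Gamma$ exactly when $X\subset A$ or $X\cap A=\emptyset$. Since no small contour encloses a large one, summing over the small contours gives
$$t^{|\Gamma|}z^{|A|}\exp\Big(\sum_{X\subset A}\phi_X(1/z)+\sum_{X\cap A=\emptyset}\phi_X(z)\Big).$$
Dividing by $\Xi(\mathcal S_{\rm sm})$ and using the definition of $q$, we obtain
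$$f=p_{\rm sm}+L^{-4}\log(1+R),\qquad R=\sum_{\Gamma\ne\emptyset}t^{|\Gamma|}q^{|A|}\exp\sum_X\psi_X . \tag{3.5}$$
The last sum is over the sets $X$ meeting both $A$ and its complement, and
$$\psi_X=-\nu\,\phi_X(1/z)-(1-\nu)\,\phi_X(z),\qquad \nu=|X\cap A|/|X|. \tag{3.6}$$

By (3.4), $\sum\|\psi_X\|\le|\Gamma|$. A large contour has length $m>2\ell$, and there are at most $L^44^m\le5^m$ of that length. Expanding the logarithm in (3.5) therefore expresses $f$ as an area series of size $1$, in which $p_{\rm sm}$ is a term of length zero.

A term of length $m$ involving two or more large contours has $16a\le m^2-2\ell m$, so it is not fat. In the terms with one contour, omitting the sets with $|X|>\ell/40$ changes $f$ by an area series of size $t^{\ell/400}$. Orient each contour clockwise, so that $a$ is its enclosed area. Lemma 2.2 now gives
$$f\sim\sum_{w\text{ a fat contour}}\frac{t^{|w|}}{|w|}\,q^{a(w)}e^{\Psi(w)},\qquad \Psi(w)=\sum_{|X|\le\ell/40}\psi_X(w). \tag{3.7}$$
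The sum is over words, and from now on everything takes place in the plane.

### 3.4. Cutting the contour into blocks.

We next remove the self-avoidance constraint and the interaction $\Psi$. The method is a simple form of the lace expansion of Brydges and Spencer [BS].

First extend $\psi_X$ to arbitrary words. Say that a step *crosses* $X$ if it separates two cells of $X$. If no step of $w$ crosses $X$, let $\psi_X(w)=0$. Otherwise, cut $X$ along the steps of $w$, and mark each piece that contains the cell to the right of a crossing step. Use (3.6), with $\nu$ the proportion of cells in marked pieces. For clockwise contours this agrees with the previous definition. The resulting sum $\Psi(w)$ does not depend on the starting point of the path, and it vanishes for the empty word.

Write $w_I$ for the subword on an interval $I$ of letters. For $|w|=n\geq1$, put
$$\Phi(w)=\Psi(w)-\Psi(w_{[2,n]})-\Psi(w_{[1,n-1]})+\Psi(w_{[2,n-1]}).$$
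A set $X$ contributes only if both the first and the last step cross it, and then $|X|\ge(d(w)+1)/2$. Hence
$$\|\Phi(w)\|\le4t^{(d(w)+1)/20}.$$

Call $w$ *good* if it has no immediate reversal and no two non-consecutive steps share a honeycomb vertex. Contours are the closed words that are good when read cyclically. Define
$$g(w)=\begin{cases}e^{\Phi(w)}-1&\text{if $w$ is good,}\\ -1&\text{if $w$ is not good but all its proper subwords are,}\\ 0&\text{otherwise.}\end{cases}$$
A word of the second kind is either a reversal or has $d(w)\le2$ and $|w|\ge4$. In both cases it is slack. Therefore $\|g\|\le1$, and
$$\|g(w)\|\le t^{|w|/40}\quad\text{if $w$ is not slack.} \tag{3.8}$$

Among the subwords of $w$ starting at a given letter, at most one is of the second kind, and the good ones end on distinct edges. The sum of $\|g\|^{1/2}$ over these subwords is thus at most $2$. Summing over all families $\mathcal F$ of intervals of length at most $\ell$, in a linear or cyclic word $w$, we get
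$$\sum_{\mathcal F}\prod_{I\in\mathcal F}\|g(w_I)\|^{1/2}\le e^{2|w|}. \tag{3.9}$$

**Lemma 3.3.** *Let $w$ be fat. The product $\prod_I(1+g(w_I))$ over the cyclic intervals with $|I|\le\ell$ equals $e^{\Psi(w)}$ if $w$ is a contour, and equals $0$ otherwise.*

*Proof.* If $w$ is not a contour, then by Lemma 2.1(i) some subword of length at most $\ell$ is not good. A minimal such subword contributes the factor $0$.

If $w$ is a contour, the product is $\exp\sum_I\Phi(w_I)$. Fix $X$ with $|X|\le\ell/40$. By Lemma 2.1(i), the steps crossing $X$ lie in a shortest interval $I_X$ of length at most $\ell$. Only subintervals of $I_X$ receive a contribution from $X$. These contributions telescope to $\psi_X(w_{I_X})=\psi_X(w)$. ∎

A family $\mathcal F$ *links* two adjacent letters if one of its intervals contains both. For $1\le|w|\le\ell$, let
$$k_w=t^{|w|}\sum_{\mathcal F}\prod_{I\in\mathcal F}g(w_I),$$
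summed over the families of subintervals that link every adjacent pair. For a single letter, this is $t(1+g(w))$.

Put $K_1=\sum k_ww$, regarded as an element of the free group algebra. Reducing a word does not change $x$, $y$, or $a$, and does not increase its length. We use the algebra norms
$$\Big\|\sum c_ww\Big\|_\rho=\sum\|c_w\|\,t^{-d(w)-\rho|w|}\qquad(\rho\geq0,\ w\text{ reduced}).$$

**Lemma 3.4.** *We have $\|K_1-K_0\|_{4\kappa}\le t^\kappa$ and $f\sim G_{K_1}$.*

*Proof.* Suppose $\mathcal F$ covers $n\le\ell$ consecutive letters of a linear word or of a fat word. A minimal subcover splits into two families of disjoint intervals, one of which has total length at least $n/2$. By (3.8), one of the following holds:

- (a) $\mathcal F$ contains disjoint slack intervals of total length at least $n/4$;
- (b) $\prod_{\mathcal F}\|g(w_I)\|\le t^{n/320}\prod_{\mathcal F}\|g(w_I)\|^{1/2}$.

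For a family occurring in $k_w$ with $|w|=n\ge2$, case (a) forces $d(w)\le7n/8$. Together with (3.9), the two cases give
$$\|k_w\|\le e^{2n}t^{d(w)+n/320}.$$
The same bound holds for $k_w-t$ when $n=1$. Since $1/320>6\kappa$, summing over words proves the first assertion.

Now insert Lemma 3.3 into (3.7) and expand the product into a sum over families $\mathcal F$. Cut $w$ into blocks at all pairs that $\mathcal F$ does not link. If there is no cut, or if some block is longer than $\ell$, then $\mathcal F$ covers $\ell$ consecutive letters. Lemma 2.1(ii) excludes (a), so these terms form an area series of size $t^{\ell/320}$. They are negligible.

In the remaining terms, the sum over families with given blocks $w_1,\dots,w_r$ factors as $\prod k_{w_i}$. Starting the cyclic word at one of its blocks, rather than at one of its letters, turns the factor $1/|w|$ into $1/r$. We obtain exactly the terms of $G_{K_1}$ for which the unreduced word $w_1\cdots w_r$ is fat. The other terms of $G_{K_1}$ are negligible by Lemma 2.2, since $\|k_w\|\le(e^2t)^{|w|}$. ∎

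### 3.5. Proof of Proposition 3.1.

It remains to remove the words with $x\le-2$ from $K_1$. We use a Wiener–Hopf factorization.

Let $\|\cdot\|_*$ be the algebra norm with weight $t^{(1+3\kappa)x(w)-|y(w)|-\kappa|w|}$. It is at most $\|\cdot\|_{4\kappa}$, and on words with $x<0$ it is at least $\|\cdot\|_\kappa$. Let $\Pi$ be the projection onto the words with $x<0$. Write
$$-t^{-1}(1-K_1)U=1+\Delta,\qquad \Delta=-t^{-1}U+U^2+VU+V^{-1}U+t^{-1}(K_1-K_0)U .$$
Then $\|\Delta\|_*\le1/2$ and $\|\Pi\Delta\|_*\le t^{3\kappa}$. By the contraction principle, the equation $Y=-\Pi((1+Y)\Delta)$ has a solution in the completed algebra, and
$$\|Y\|_\kappa\le\|Y\|_*\le2t^{3\kappa}.$$
The equation says that $\Pi((1+Y)(1+\Delta))=0$. Hence $(1+Y)(1-K_1)$ contains only words with $x\ge-1$.

Let $Y_\ell$ be the part of $Y$ on words of length at most $\ell$, and define $K_2$ by
$$1-K_2=(1+Y_\ell)(1-K_1).$$
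Since $\|1-K_1\|_\kappa\le6t^{-\kappa}$, we have $\|K_2-K_0\|_\kappa\le2t^\kappa$.

For fixed $|q|=1$, the trace is bounded on the unweighted $\ell^1$ algebra, so $\operatorname{tr}\log$ is additive on products of elements near $1$. No positive power of $Y_\ell$ contains a closed word. Thus $G_{K_2}=G_{K_1}$. The words of $K_2$ with $x\le-2$ come from $(Y-Y_\ell)(1-K_1)$, so their total $\|\cdot\|_{\kappa/2}$ norm is at most $t^{\kappa\ell/2}$.

Now replace each word $w$ of $K_2$ by $q^{a(w)}U^{x(w)}V^{y(w)}$. By (2.1), this does not change $G_{K_2}$. Since $|w|\le2\ell$, we have
$$\|q^{a(w)}\|\le e^{\eta_0|w|^2/4}\le t^{-\kappa|w|/2}.$$
The new element therefore satisfies (3.1). Its terms with $x\le-2$ satisfy $\sum\|k_{x,y}\|t^{-|x|-|y|}\le t^{\kappa\ell/2}$. Deleting them gives an admissible $K$. As in (3.2), the difference $G_K-G_{K_2}$ is an area series of size $2t^{\kappa\ell/2}$. Hence $f\sim G_K$. ∎

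## 4. Sums over closed walks cannot be continued.

Write $q=e^\zeta$ and $\zeta=\eta+i\alpha$.

**Theorem B.** *For each $c_0>0$ there are $C_0\ge16$ and $b_0$ such that the following holds for $b\geq b_0$ and $L\ge L_0(b)$. Let $K$ be admissible, and let $f$ satisfy $\sum|\hat f(n)|\le2L$ and $[f-G_K]\le t^{c_0L}$. For $\alpha_0\in\mathbb R$, let*
$$\mathcal R=\{0\le\eta\le\eta_0,\ |\alpha-\alpha_0|\le C_0b/L\}.$$
*Then no function $Q$, continuous on $\mathcal R$ and holomorphic inside it, satisfies both*
$$|Q|\le t^{-L}\ \text{ on }\mathcal R\qquad\text{and}\qquad|Q(i\alpha)-f(e^{i\alpha})|\le t^{8L}\ \text{ for } i\alpha\in\mathcal R.$$

Throughout this section we suppose that such a $Q$ exists, and we write $G=G_K$. Let
$$\sigma=\min(c_0,\kappa)/100,\qquad\epsilon=\sigma^2/1000,\qquad \zeta_0=2b/L+i\alpha_0,\qquad r_0=\sigma b/L .$$
Let $\mathcal D$ and $\mathcal D'$ be the closed discs about $\zeta_0$ of radii $2r_0$ and $r_0$. For $\zeta\in\mathcal D$, put
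$$N=N(\zeta)=2b/\eta .$$
This is the side of the critical square droplet. We have $|q|^N=t^{-2}$ and $|N-L|\le2\sigma L$.

The contradiction will come from the strict subharmonicity of $N$. For $\zeta\in\mathcal D'$,
$$\frac1{2\pi}\int_0^{2\pi}N(\zeta+r_0e^{i\theta})\,d\theta=\frac{2b}{\sqrt{\eta^2-r_0^2}}\ \ge\ N(\zeta)+\frac{br_0^2}{\eta^3}\ \ge\ N(\zeta)+30\epsilon L. \tag{4.1}$$

### 4.1. Truncation outside the circle.

We first show that a continuation must be close to the series stopped at the critical droplet. The argument is in the spirit of M. Riesz's proof of Fatou's theorem on power series.

**Lemma 4.1.** *If $C_0$ is large enough in terms of $\epsilon$, there is a function $F$, holomorphic near $\mathcal D$, such that*
$$|F-S_NG|\le t^{2N-\epsilon L}e^{O(L)}$$
*at each $\zeta\in\mathcal D$, where $N=N(\zeta)$.*

*Proof.* Fix a number $N$ with $|N-L|\le2\sigma L$, and consider $\varphi=(Q-S_Nf)e^{-N^2\zeta}$ on $\mathcal R$. We have $|\varphi|\le t^{-2L}$ everywhere. Since $[f]\le e^{O(L)}$, we also have $|\varphi|\le t^{4N}e^{O(L)}$ on the side $\eta=0$.

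The latter bound holds on the side $\eta=\eta_0$ as well. There, $Q$ and the frequencies $n\le L^2/4$ contribute at most $t^{10L}$. Each frequency with $L^2/4<n\le N^2$ contributes at most
$$[f]\,t^{4\sqrt n}e^{-\eta_0(N^2-n)}\le[f]\,t^{4N},$$
by (2.4).

After rescaling by $L/b$, the rectangle has width $16$ and length $2C_0$. Choose $C_0$ so that its two remaining sides have harmonic measure at most $\epsilon/7$ from every point of $\mathcal D$. The two-constants theorem gives $|\varphi|\le t^{4N-\epsilon L}e^{O(L)}$ on $\mathcal D$. At the points where $\eta=2b/N$, this says
$$|Q-S_Nf|\le t^{2N-\epsilon L}e^{O(L)}.$$

Let $F=Q-S_L(f-G)$, which does not depend on $N$. Then
$$F-S_NG=(Q-S_Nf)+(S_N-S_L)(f-G).$$
At the same points, the last term is at most
$$t^{c_0L}\,t^{4(N-2\sigma L)}e^{\eta(N+2\sigma L)^2}\le t^{2N+(c_0-17\sigma)L}\le t^{2N}.\qquad∎$$

Next we truncate by vertical extent. Introduce an extra weight $s$ for each vertical unit step, and let
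$$G^h(q,s)=\sum_{h_P\le h}c_P(q)\,q^{a_P}s^{\sum|y_i|},\qquad h_*=\lfloor N-20/\eta\rfloor,\qquad s_0=\frac1{100t}.$$
We have $e^{\eta h_*/2}\le s_0$. By (2.2) and (3.2), the series $G^{h_*}(q',s)$ converges uniformly for $|\log|q'||\le\eta$ and $|s|\le s_0$, and its modulus there is at most $1/10$.

**Lemma 4.2.** *For $\zeta\in\mathcal D$, we have $|S_NG(q)-G^{h_*}(q,1)|\le t^{2N}e^{O(L)}$.*

*Proof.* Both expressions are sums of terms $\hat c_P(n)q^{a_P+n}$. We estimate the terms that occur in only one of them. Recall that $\sum_{m_P=m}\|c_P\|\le(100t)^m$, and note that $\sum_n|\hat c_P(n)|e^{\eta|n|}\le L\|c_P\|$.

Drop the subscript $P$ from $m,a,h$, and put $M=m/2-h\geq0$. By (2.2),
$$t^me^{\eta a}\le t^{2N}e^{\eta(h-N)(M-N)}. \tag{4.2}$$

First consider the terms with $a+n\le N^2$ and $h>h_*$. Those with $m\ge4N$ contribute at most $Lt^{-2N}\sum_{m\ge4N}(100t)^m$. If $m<4N$, then $h+M<2N$. The exponent in (4.2) is then at most $0$ when $h\ge N$, and at most $20N$ when $h_*<h<N$.

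Now consider the terms with $a+n>N^2$ and $h\le h_*$. If $m\ge4N$, the exponent in (4.2) is at most $-10(m-4N)$, which makes the sum over $m$ converge geometrically. If $m<4N$, then (2.4) gives
$$\sum_{n>N^2-a}|\hat c_P(n)|e^{\eta(a+n)}\le L\|c_P\|\,t^{-2N}e^{-\eta_0(N^2-m^2/16)}\le L\|c_P\|\,t^{2N-m}.$$

In each of the four cases, the total is at most $t^{2N}e^{O(L)}$. ∎

### 4.2. The Harper matrix.

Define a matrix $H=H(u,q,s)$, indexed by the integers, by
$$H_{r,r+y}=\mathbf 1_{y=0}-s^{|y|}\sum_{x\ge-1}k_{x,y}(q)\,(uq^r)^x .$$
For a finite set $B\subset\mathbb Z$, let $D_B(u,q,s)$ be the corresponding principal minor. Also let
$$\Theta(q,s)=\frac1{2\pi}\int_0^{2\pi}\log\Big(t^{-1}\sum_yk_{-1,y}(q)\,s^{|y|}e^{iy\theta}\Big)d\theta .$$
By (3.1), $\Theta$ is holomorphic for $|\log|q||<\eta_0$ and $|s|\le s_0$, with $|\Theta|\le4t^\kappa$.

The next lemma is an analog of the Thouless formula [T]. It shows that the sum over walks locates a zero of the determinant. It is the reason for requiring $x\ge-1$.

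**Lemma 4.3.** *Let $\zeta\in\mathcal D$ and $h=h_*$, and suppose $[-h,h]\subset B$. Then*
$$D_B\big(te^{\Theta(q,s)+G^h(q,s)},\,q,\,s\big)$$
*vanishes to order at least $2h+2$ at $s=0$.*

*Proof.* Keep $h$ fixed and let $q$ vary. The Taylor coefficients in $s$ are holomorphic for $|\log|q||<\eta$ and continuous up to the boundary. We may therefore assume that $|q|=1$ and that $q$ is not a root of unity. Take $s$ small, and write $\equiv$ for congruence modulo $s^{2h+2}$.

By Rouché's Theorem, $H_{00}(u)$ has exactly one zero $u_0$ with $0<|u_0|\le1$, and it is simple. At $s=0$ the matrix is diagonal, with entries $H_{00}(uq^r)$. So for each finite $B\ni0$, the minor $D_B$ has a simple zero $u=\lambda_B(s)$ with $\lambda_B(0)=u_0$.

Expand the Schur complement $D_B/D_{B\setminus\{0\}}$ about the diagonal, as a sum over loops in $B$ based at $0$. A loop that leaves $[-h,h]$ carries a factor $s^{2h+2}$. Hence, modulo $s^{2h+2}$, the zero $\lambda_B$ depends only on $B\cap[-h,h]$. It suffices to compute $\lambda_{[-h,h]}$.

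On $|u|=1$, the matrix $H$ is close to the identity. Thus $\log D_{[0,n]}=-\sum_r r^{-1}\operatorname{Tr}(1-H|_{[0,n]})^r$ is single-valued on this circle. Its mean value is $-\Sigma_n$, where
$$\Sigma_n=\sum_P(n+1-h_P)_+\,c_P\,q^{a_P}s^{\sum|y_i|}.$$
It follows that the polynomial $u^{n+1}D_{[0,n]}$ has exactly $n+1$ zeros in the unit disc. By translation of the indices, they are $q^{-j}\lambda_{[-j,n-j]}$ for $0\le j\le n$.

The value of this polynomial at $u=0$ is $(-1)^{n+1}q^{-n(n+1)/2}T_n$, where $T_n$ is the Toeplitz determinant of size $n+1$ with entries $k_{-1,y}s^{|y|}$. Divide the polynomial by its linear factors in the disc, and apply the mean value property to the logarithm of the quotient. This gives
$$\prod_{j=0}^n\lambda_{[-j,n-j]}=T_ne^{\Sigma_n}.$$

Divide the identity for $n=2h$ by the one for $n=2h-1$. For $j<h$ we have $\lambda_{[-j,2h-j]}\equiv\lambda_{[-j,2h-1-j]}$, and for $j>h$ we have $\lambda_{[-j,2h-j]}\equiv\lambda_{[-j+1,2h-j]}$. Only the factor with $j=h$ survives, so
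$$\lambda_{[-h,h]}\equiv\frac{T_{2h}}{T_{2h-1}}\,e^{\Sigma_{2h}-\Sigma_{2h-1}}.$$
Here $\Sigma_{2h}-\Sigma_{2h-1}=G^{2h}\equiv G^h$. The same trace expansion, applied to $t^{-n-1}T_n$, gives $T_{2h}/T_{2h-1}\equiv te^\Theta$. ∎

### 4.3. Bounds for the minors.

Let $J=\lfloor(1+3\sigma)L\rfloor$, and restrict $H$ to $[-J,J]$. Suppose that $\zeta\in\mathcal D$ and $|\log(u/t)|\le1$, and put
$$\omega_r=\max\{1,\ e^{-\eta r},\ e^{\eta(r-N)}\}.$$
At $s=1$, write $H=H^0+E$, where $H^0$ is the tridiagonal matrix coming from $K_0$:
$$H^0_{rr}=1-tuq^r-\frac t{uq^r},\qquad H^0_{r,r\pm1}=-t .$$
Since $\eta J\le(2+10\sigma)b$, we have $t^{1+\kappa/2}|uq^r|\le1$. Also $t/|uq^r|\le e\,\omega_r$. Hence (3.1) gives
$$\sum_y|E_{r,r+y}|\,t^{-(1+\kappa/2)|y|}\le6t^\kappa\omega_r. \tag{4.3}$$
It follows that, for all $|s|\le s_0$, row $r$ of $H$ has absolute sum at most $C\omega_r$. Moreover,
$$\sum_{|r|\le J}\log\omega_r=\frac{\eta J^2}2+\frac{\eta(J-N)^2}2+O(b)=\eta J^2-2bJ+bN+O(b). \tag{4.4}$$

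We remove the harmonic part of (4.4) by setting $\widetilde M=q^{-J^2}t^{-2J}M$ for every minor $M$. A determinant is at most the product of its absolute row sums, so every minor satisfies
$$|\widetilde M|\le t^{-N}e^{O(L)}\le t^{-N-\epsilon L}. \tag{4.5}$$

From now on, minors are evaluated at $s=1$ and
$$u=u(\zeta):=t\exp\big(\Theta(q,1)+F(\zeta)\big).$$
They are then holomorphic functions of $\zeta$ near $\mathcal D$. Lemmas 4.1 and 4.2 show that $|\log(u/t)|\le1/2$.

**Lemma 4.4.** *If $\zeta\in\mathcal D$ and $[-h_*,h_*]\subset B\subset[-J,J]$, then $|\widetilde D_B|\le t^{N-2\epsilon L}$.*

*Proof.* Apply the Schwarz Lemma on $|s|\le s_0$ to the function in Lemma 4.3. By (4.5), its normalized value at $s=1$ has modulus at most
$$(100t)^{2h_*+2}\,t^{-N}e^{O(L)}\le t^Ne^{O(L)}.$$
Here we used $t^{-40/\eta}=e^{20N}$.

By Lemmas 4.1 and 4.2, replacing $G^{h_*}(q,1)$ with $F$ changes $\log u$ by at most $t^{2N-\epsilon L}e^{O(L)}$. Cauchy's estimate in $\log u$, together with (4.5), shows that $\widetilde D_B$ changes by at most $t^{N-\epsilon L}e^{O(L)}$. ∎

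The diagonal of $H$ can be small only near the rows $0$ and $N$. We choose two indices just outside this range:
$$j_-=-\lceil2L/b\rceil,\qquad j_+=\lceil N+2L/b\rceil .$$
Both lie in $[-J,J]$, and $j_-$ does not depend on $\zeta$. Let $M_+$ be the minor obtained by deleting row $j_+$ and column $j_-$. Let $M_-$ be the one obtained by deleting row $j_-$ and column $j_+$.

**Lemma 4.5.** *On $\mathcal D$, we have $|\widetilde M_\pm|\ge t^{\epsilon L}$.*

*Proof.* Consider $M_+$. In the rows with $j_-\le r<j_+$, choose the entry in column $r+1$ as a pivot. In the other rows, choose the diagonal entry. Each remaining row and column then contains exactly one pivot.

Choose positive numbers $g_r$ with $g_{r+1}/g_r=t^{-1-\kappa/2}$ for $j_-\le r<j_+$, and $g_{r+1}=g_r$ otherwise. Multiply each entry $H_{rr'}$ by $g_{r'}/g_r$. By (4.3), the entries of $E$ in row $r$ still have absolute sum at most $6t^\kappa\omega_r$.

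Both $\eta|j_-|$ and $\eta(j_+-N)$ lie in $[3,5]$. For $r<j_-$ or $r>j_+$, we therefore have $\omega_r\ge e^3$ and $|H^0_{rr}|\ge\omega_r/2$, while the two neighboring entries of $H^0$ still have modulus $t$. For $j_-\le r<j_+$, we have $\omega_r\le e^5$. In these rows the rescaled pivot has modulus at least $t^{-\kappa/2}-1$, and the other entries have absolute sum at most $C$.

Thus in every rescaled row, the pivot is at least twice the absolute sum of the other entries. After division of each row by its pivot, all eigenvalues lie within $1/2$ of $1$. Rescaling multiplies the determinant and the product of the pivots by the same factor. So $|M_+|$ is at least $2^{-2J}$ times the product of the moduli of the original pivots, and
$$|M_+|\ge e^{-O(L)}\,t^{j_+-j_-}\prod_{|r|\le J}\omega_r\ge e^{-O(L)}\,t^N\prod_{|r|\le J}\omega_r .$$
By (4.4), $|\widetilde M_+|\ge e^{-O(L)}\geq t^{\epsilon L}$.

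For $M_-$, take the pivots in column $r-1$ for $j_-<r\le j_+$, and replace $g_r$ by $1/g_r$. ∎

### 4.4. Proof of Theorem B.

Let $D=D_{[-J,J]}$. Let $D_-$, $D_+$, and $D_{-+}$ be the principal minors obtained from it by deleting $j_-$, $j_+$, and both indices, respectively.

By Lemma 4.4, $|\widetilde D|\le t^{N-2\epsilon L}$ on $\mathcal D$. Since $\log|\widetilde D|$ is subharmonic, (4.1) improves this to
$$|\widetilde D|\le t^{N+28\epsilon L}\qquad\text{on }\mathcal D'.$$

At each point of $\mathcal D'$, the Desnanot–Jacobi identity gives
$$\widetilde D_-\widetilde D_+=\widetilde M_+\widetilde M_-+\widetilde D\,\widetilde D_{-+}.$$
The first term on the right has modulus at least $t^{2\epsilon L}$, by Lemma 4.5. The second has modulus at most $t^{27\epsilon L}$, by (4.5). Hence $|\widetilde D_-\widetilde D_+|\ge t^{3\epsilon L}$.

Since $j_+>h_*$, Lemma 4.4 applies to $D_+$. Combining it with (4.5), we find
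$$N-5\epsilon L\ \le\ b^{-1}\log|\widetilde D_-|\ \le\ N+\epsilon L\qquad\text{on }\mathcal D'.$$

The index $j_-$ is constant, so $\widetilde D_-$ is a single holomorphic function, and we have just shown that it has no zeros on $\mathcal D'$. Thus $b^{-1}\log|\widetilde D_-|$ is harmonic there. By (4.1), its mean over $\partial\mathcal D'$ is at least $N(\zeta_0)+25\epsilon L$. Its value at the center is at most $N(\zeta_0)+\epsilon L$. This is a contradiction. ∎

## 5. Completing the proof of Theorem A′.

We begin with the upper bound. By (3.3) and (3.5), $|p-p_{\rm sm}|\le t^\ell$ on the unit circle. Lemma 3.2 then bounds the $n$-th Taylor coefficient of $p$:
$$|p_n|\le t^\ell+e^{-2\eta_0n}.$$
Taking $L=\lfloor\sqrt n\rfloor$ gives $|p_n|\le e^{-cb\sqrt n}$ for large $n$. Hence $p$ is $C^\infty$ on the closed disc, and $\sum n^k|p_n|\le(C/b^2)^k(k!)^2$ for $k\ge k_0(b)$.

For the lower bound, let $c_0$ be the absolute constant in Proposition 3.1(iii), and let $C_0$ be given by Theorem B. Put
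$$\tau=\frac1{800C_0},\qquad R_k=\frac{b^2}{\tau k},\qquad \mathsf p(\theta)=p(e^{i\theta}).$$
Suppose that, for some large $k$ and some $\theta_0$,
$$|\mathsf p^{(k)}(\theta)|\le(\tau/b^2)^k(k!)^2\qquad\text{for }|\theta-\theta_0|\le R_k .$$
Let $Q_0$ be the Taylor polynomial of $\mathsf p$ at $\theta_0$ of degree $k-1$. On this interval,
$$|\mathsf p(\theta)-Q_0(\theta)|\le\big(|\theta-\theta_0|/R_k\big)^k,$$
and so $|Q_0|\le2$ there. Bernstein's inequality for the growth of a polynomial off an interval gives
$$|Q_0(\theta)|\le2e^{k|\theta-\theta_0|/R_k}\qquad(\theta\in\mathbb C).$$

Apply Proposition 3.1 with $L=\lfloor k/(9b)\rfloor$, so that $9bL\le k\le10bL$. Choose $\alpha_0$ with $\xi(i\alpha_0)=i\theta_0$, and put $Q(\zeta)=Q_0(\xi(\zeta)/i)$. On $\mathcal R$,
$$|\xi(\zeta)-i\theta_0|\le4C_0b/L\le R_k/20 .$$
Therefore $|Q|\le2e^{bL/2}\le t^{-L}$ on $\mathcal R$, while on its side $\eta=0$,
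$$|Q-f|\le20^{-k}+t^{L^2/5}\le t^{8L}.$$
This contradicts Theorem B and proves Theorem A′.

If $p$ continued through a point of the circle, its derivatives would be bounded by $A^kk!$ on some arc, for some constant $A$. So Theorem A follows as well. ∎

## 6. Physical Interpretation.

With free boundary conditions, the zeros of the partition function lie on the unit circle [LY]. The finite-volume pressures converge to $p$ on the disc, so the normalized counting measures of the zeros converge to the measure $\mu$ determined by
$$1-2zp'(z)=\int\frac{e^{i\theta}+z}{e^{i\theta}-z}\,d\mu(\theta). \tag{6.1}$$
At low temperature, the location and density of the zeros were described in [BBCKK]. Theorem A′ determines the exact regularity of this density. Recall that a function is *Gevrey of order $s$* if its $k$-th derivatives are bounded by $A^{k+1}(k!)^s$ for some $A$.

**Corollary 6.1.** *For every $\beta\ge\beta_0$, the limiting density $\varrho$ of Lee–Yang zeros is Gevrey of order $2$. On no arc is it Gevrey of any order $s<2$. In particular, it is nowhere real analytic.*

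*Proof.* By (6.1), $2\pi\varrho(\theta)=1-2\operatorname{Re}\big(e^{i\theta}p'(e^{i\theta})\big)$, which gives the first assertion.

Suppose $\varrho$ is Gevrey of order $s\in(1,2)$ on an arc. Choose a cutoff $\chi$ of the same order, supported in this arc and equal to $1$ on a smaller one. The Fourier coefficients of $\chi\varrho$ decay exponentially in $|n|^{1/s}$, so its contribution to (6.1) has boundary values that are Gevrey of order $s$. The contribution of $(1-\chi)\varrho$ is holomorphic across the smaller arc. Thus $p$ is Gevrey of order $s$ there, contrary to Theorem A′. ∎

In Langer's picture [La], one reaches the metastable phase by continuing the pressure around $\mathsf h=0$ through imaginary fields. The Mayer coefficients $p_n$ are then given by a dispersion integral along a cut starting at $z=1$. On the square lattice this cannot hold exactly.

**Corollary 6.2.** *For every $\beta\ge\beta_0$, there is no finite complex measure $\nu$ on $[1,\infty)$ such that $p_n=\int x^{-n}\,d\nu(x)+O(r^n)$ with $r<1$. Moreover, $p$ satisfies no nontrivial linear differential equation in $z$ with polynomial coefficients.*

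*Proof.* Either property would continue $p$ through all but finitely many points of the circle. ∎

*Remark.* We have made no attempt to optimize $\beta_0$. The proof uses low temperature and the fact that contours are curves. It does not settle the question for $d\ge3$ or for temperatures near the critical one. It also makes no assertion about the scaling limit considered in [FZ], where the lattice is no longer present.
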